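\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\eps}{\epsilon}

\title{Matroid Ports: Expansion, Entropy, and Polynomially Large Shares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A matroid port is an access structure whose authorized sets are those that span a fixed element of a
matroid. Every access structure with an ideal secret sharing scheme is a port, and Shannon's
inequalities cannot show that any port needs shares larger than the secret. The published lower bounds
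on the information ratio of ports are constants below $3/2$.
We show that the ratio can grow polynomially. There are ports on $N$ participants for which every
scheme, linear or not, has a share that is $\Omega(N^{1/155})$ times as large as the secret.
The bound tolerates a constant fraction of leakage, holds for the average share, and has an explicit
version with a smaller exponent. In particular, the Zhang--Yeung inequality can improve the Shannon
bound by a polynomial factor.

The proof extends the expander-based matroid construction of Balcan and Harvey, so that exponentially
many prescribed gadgets fit into one small matroid. We combine it with lexicographic products from
index coding and with a conditioning argument that makes shares nearly independent.
\end{abstract}

\section{Introduction}

Secret sharing allows a dealer to distribute a secret so that prescribed coalitions of participants can
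recover it and the other coalitions learn nothing. It is a basic component of secure computation and
threshold cryptography~\cite{Beimel}. The cost of a scheme is its \emph{information ratio}, the entropy
of the largest share divided by the entropy of the secret. The ratio is at least $1$, and schemes that
attain this value are called \emph{ideal}.

Matroids enter through a theorem of Brickell and Davenport~\cite{BD}: the access structure of every
ideal scheme comes from a matroid. The converse fails, as Seymour~\cite{Seymour} showed with the
V\'amos matroid. In this work we ask how badly it can fail.

Formally, let $\rho$ be the rank function of a matroid on $E \cup \{p_0\}$. The elements of $E$ are the
participants and $p_0$ is the dealer. The \emph{port} of the matroid at $p_0$ is
\[
  \Gamma ~=~ \{\, A \subseteq E \;:\; \rho(A \cup \{p_0\}) = \rho(A) \,\}.
\]
Let $\sigma(\Gamma)$ be the infimum of the information ratios of the schemes in which the sets in
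$\Gamma$ determine the secret and all other sets are independent of it. Beimel, Livne and
Padr\'o~\cite{BLP} gave the first port with $\sigma(\Gamma)>1$, and a series of papers has improved their
constant $10/9$. This line of work leaves open whether $\sigma$ is bounded on ports, and even whether
it can exceed $3/2$. The difficulty is that the rank function satisfies all of Shannon's inequalities
and looks exactly like the entropy function of an ideal scheme. Any lower bound must therefore come
from non-Shannon inequalities.

We prove that there are ports on $N$ participants with $\sigma(\Gamma) = \Omega(N^{1/155})$.
The same construction has consequences in two directions.
\begin{itemize}
\item Secret sharing: The bound persists for imperfect schemes and for the average share size.
There are also explicit ports with $\sigma(\Gamma)=\Omega(N^{1/309})$.
\item Information inequalities: The standard linear programming bound on the information ratio can be
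off by a polynomial factor. Adding one known four-variable inequality raises its value from $1$ to
$N^{\Omega(1)}$.
\end{itemize}

\subsection{Our Results and Techniques}

We describe the matroids first, and then the way they are used.

\subsubsection{New Structural Results}

\paragraph{Packing gadgets along an expander}
Balcan and Harvey~\cite{BH} constructed matroids in which superpolynomially many sets can be declared
to have low or high rank, independently of one another. They let the sets form a lossless expander,
impose constraints only for collections of fewer than $\tau$ sets, and truncate the rank. An uncrossing
argument shows that the result is a matroid.

We show that this idea can carry much more than one bit per set. Fix a pool $B$ of participants and an
exponentially large family of matroids on $B$, with nullity functions $\psi_t$. We attach each $\psi_t$
to a set $P_t$ of further participants, where the sets $P_t$ form an expander. Theorem~\ref{thm:pack}
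gives a single matroid whose port obeys the rule
\begin{equation}\label{eq:rule}
  S \cup X \in \Gamma \quad\Longleftrightarrow\quad |P_t \setminus X| \le \psi_t(S)
  \qquad\qquad \text{for all } t,\ S \subseteq B,\ X \subseteq P_t .
\end{equation}
In our application the matroid has only $O(|B|)$ elements.

\paragraph{Powers of the V\'amos matroid}
Each of our gadgets is a copy of the $\ell$-fold lexicographic power of the V\'amos matroid. Its total
nullity is proportional to $4^\ell$, and we can take $|P_t|$ to be of the same order.

\subsubsection{Lower Bounds for Secret Sharing}

\paragraph{Gadgets as broadcasts}
Rule \eqref{eq:rule} forces the shares of $P_t$ to act like the broadcast of an index code, with the
shares of $B$ as messages. Whenever adding $x$ to $S$ increases $\psi_t$, the broadcast must tell
someone who knows the shares of $S$ something new about the share of $x$. If the messages were
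independent, an argument of Blasiak, Kleinberg and Lubetzky~\cite{BKL} would show that the broadcast
has entropy proportional to at least $(45/11)^\ell$. This exceeds $|P_t|$ by a factor of order
$(45/44)^\ell$.

\paragraph{Making the messages independent}
A scheme is free to correlate the shares of $B$, and then the index coding argument does not apply.
However, small shares cannot be correlated everywhere. After conditioning on a random part of the pool,
a random tuple of shares is nearly independent. To use this we need a gadget on \emph{every} tuple, and
there are exponentially many tuples. This is where the packing theorem is essential. With disjoint
sets $P_t$, the same argument would give only $(\log N)^{\Omega(1)}$.

\subsection{Related Work}

\paragraph{Secret sharing for matroid ports}
Mart\'i-Farr\'e and Padr\'o~\cite{MP} showed that every access structure with $\sigma<3/2$ is a port,
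and that Shannon's inequalities give only the bound $1$ for ports. Beimel and Livne~\cite{BL} proved an
additive lower bound for the V\'amos matroid. The multiplicative bound of~\cite{BLP} for its ports was
improved by Metcalf-Burton~\cite{MB}, by Farr\`as, Kaced, Mart\'in and Padr\'o~\cite{FKMP}, and by
G\"urp{\i}nar and Romashchenko~\cite{GR}, who reached $561/491 \approx 1.14$. Bamiloshin, Ben-Efraim,
Farr\`as and Padr\'o~\cite{BBFP} treated many other small matroids. To our knowledge, all published
bounds for general schemes on ports are below $3/2$. Counting gives exponential bounds for linear
schemes with a fixed field and secret dimension~\cite{Farras}, but says nothing about general schemes.

\paragraph{General access structures}
Csirmaz~\cite{Csirmaz} proved a lower bound of $\Omega(N/\log N)$, which Williamson~\cite{Williamson}
recently improved to $\Omega(N)$. Both proofs use only Shannon's inequalities, so they cannot apply to
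ports. Our Lemma~\ref{lem:cross} is the basic step of Csirmaz's argument. Beimel and Orlov~\cite{BO}
showed that the Zhang--Yeung inequality cannot give a superlinear bound for any access structure.

\paragraph{Matroids from expanders}
The uncrossing, the cutoff $\tau$ and the use of lossless expanders in Section~\ref{sec:pack} are due
to Balcan and Harvey~\cite{BH}, who used them to prove lower bounds for learning submodular functions.
Our contribution there is to replace their cardinality constraints by arbitrary nullity functions, and
to show that each gadget survives intact.

\paragraph{Index coding}
Blasiak, Kleinberg and Lubetzky~\cite{BKL} turned matroids that violate an information inequality into
hard index coding instances, and amplified the gaps with lexicographic products. For independent
messages, Lemma~\ref{lem:broadcast} is essentially their argument applied to the V\'amos matroid. We
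need a version that allows small correlations, and we need the product to be a matroid. We prove both
directly.

\paragraph{Reducing correlation by conditioning}
Lemma~\ref{lem:pin} is a form of the pinning, or correlation rounding, lemma of
Montanari~\cite{Montanari} and of Raghavendra and Tan~\cite{RT}. We use it to pass from secret sharing
to index coding.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:structure} constructs the matroids, and
Section~\ref{sec:lower} proves the lower bound and its extensions. Section~\ref{sec:lp} states the
consequence for linear programming bounds. The appendix constructs the expanders.

\section{Preliminaries: Matroids, Entropy and Secret Sharing}\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $S+x = S\cup\{x\}$ and $y_+=\max\{y,0\}$. All random variables have
finite range. For a family $(\xi_x)$ of random variables, $\xi_A$ is the tuple $(\xi_x)_{x\in A}$.
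Entropy and mutual information are denoted by $H$ and $I$. Throughout, $\gamma = 45/44$.

\subsection{Matroids and Nullity Functions}
A \emph{matroid} on a finite set $\Omega$ is given by its rank function $\rho:2^\Omega\to\bZ$, which is
monotone and submodular and satisfies $0\le\rho(X)\le|X|$. See~\cite{Oxley} for background. Its
\emph{nullity function} is $\nu(X)=|X|-\rho(X)$. Thus $\nu$ is a nullity function if and only if
\begin{itemize}
\item $\nu(\emptyset)=0$,
\item $\nu(X+x)-\nu(X)\in\{0,1\}$ for all $X$ and $x$, and
\item $\nu$ is supermodular, that is, $\nu(X)+\nu(Y)\le\nu(X\cup Y)+\nu(X\cap Y)$.
\end{itemize}

Split $[8]$ into four pairs $a,b,c,d$, and write unions of pairs by juxtaposition. The \emph{V\'amos
matroid} has rank $4$, and its only dependent sets of size at most $4$ are $ac$, $ad$, $bc$, $bd$ and
$cd$. We denote its nullity function by $\mu$. It equals $1$ on these five sets, $0$ on $ab$ and on each
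single pair, $2$ on each union of three pairs, and $4$ on $[8]$.

\subsection{Secret Sharing Schemes}
\begin{definition}
Let $\Gamma\subseteq 2^E$ be closed under supersets and let $\eps\ge0$. An \emph{$\eps$-scheme} for
$\Gamma$ consists of a secret $\xi_0$ with $H(\xi_0)>0$ and shares $(\xi_x)_{x\in E}$ such that
\[
  H(\xi_0\mid\xi_A)\le\eps H(\xi_0) \ \text{ for } A\in\Gamma,
  \qquad
  H(\xi_0\mid\xi_A)\ge(1-\eps)H(\xi_0) \ \text{ for } A\notin\Gamma.
\]
Its \emph{information ratio} is $\max_{x\in E}H(\xi_x)/H(\xi_0)$. A $0$-scheme is called \emph{perfect},
and $\sigma(\Gamma)$ is the infimum of the ratios of the perfect schemes.
\end{definition}
We always choose the base of the logarithm so that $H(\xi_0)=1$.

\subsection{The Zhang--Yeung Inequality}
We use the following result without proof.

\begin{theorem}[Zhang and Yeung~\cite{ZY}]\label{thm:zy}
Any four random variables $Y_a,Y_b,Y_c,Y_d$ satisfy
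\begin{equation}\label{eq:zy}
  I(Y_a;Y_b)+I(Y_a;Y_c,Y_d)+3I(Y_c;Y_d\mid Y_a)+I(Y_c;Y_d\mid Y_b)-2I(Y_c;Y_d)~\ge~0.
\end{equation}
\end{theorem}

By averaging, \eqref{eq:zy} also holds with every term conditioned on a fifth variable. Written in
terms of the joint entropies $h$, its left side is the linear functional
\begin{equation}\label{eq:delta}
\begin{split}
  \Delta(h) ~=~ & 3h(ac)+3h(ad)+3h(cd)+h(bc)+h(bd)\\
   & -4h(acd)-h(bcd)-h(ab)-h(a)-2h(c)-2h(d).
\end{split}
\end{equation}
The positive coefficients sum to $11$ and the negative ones to $-11$. For the V\'amos nullity function
we get $\Delta(\mu)=11-8-2=1$.

\section{New Structural Results About Matroids}\label{sec:structure}

\subsection{A Small Matroid with Exponentially Many Gadgets}\label{sec:pack}

For a family of sets $(P_t)_{t\in\cT}$ and $J\subseteq\cT$, let $P(J)=\bigcup_{t\in J}P_t$.

\begin{definition}
The family $(P_t)_{t\in\cT}$ is \emph{$(R,L)$-expanding} if $|P_t|=R$ for every $t$, and
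$|P(J)|\ge\frac34R|J|$ for every $J\subseteq\cT$ with $|J|\le L$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:pack}
Let $(\psi_t)_{t\in\cT}$ be nullity functions on a set $B$, with $\psi_t(B)\le r$ for every $t$. Let
\[
  R\ge4(r+1),\qquad D=|B|+R+1,\qquad \tau=\lceil 2D/R\rceil ,
\]
and let $(P_t)_{t\in\cT}$ be an $(R,2\tau)$-expanding family of subsets of a set $Q$ disjoint from $B$.
Then there is a matroid on $\Omega = B\cup Q\cup\{p_0\}$ whose port $\Gamma$ at $p_0$ satisfies
\eqref{eq:rule}.
\end{theorem}

Expanding families exist with $|Q|=O(D)$ and with $|\cT|$ exponential in $R$
(Lemma~\ref{lem:expander}). The functions $\psi_t$ need not be related to one another in any way.

\subsubsection{Discussion of Theorem~\ref{thm:pack} and Outline of the Construction}

A single gadget is easy to build. Put $\hat P_t=P_t+p_0$ and define
\begin{equation}\label{eq:nu}
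  \nu_t(Y)~=~\big(\,\psi_t(Y\cap B)+1-|\hat P_t\setminus Y|\,\big)_+
  \qquad\text{for } Y\subseteq\Omega .
\end{equation}
We will see that $\nu_t$ is a nullity function whose port obeys \eqref{eq:rule} for this one value of $t$.

To impose all the gadgets together, it is natural to give $X$ the rank
$\min_{Y\supseteq X}\big(|Y|-\sum_t\nu_t(Y)\big)$. This fails when there are more gadgets than
elements, because $Y=\Omega$ then gives a negative value. Following~\cite{BH}, we allow fewer than
$\tau$ gadgets to be used at a time and cap the rank at $D$. Expansion then does two jobs. It ensures
that any $\tau$ gadgets already reach the cap, so that we obtain a matroid. It also ensures that using
an additional gadget costs more elements than the nullity it provides, so that the gadgets do not
disturb each other.

\subsubsection{The Gluing Construction}

Let $(\nu_t)_{t\in\cT}$ be arbitrary nullity functions on a set $\Omega$. For $J\subseteq\cT$ and
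$Y\subseteq\Omega$, define
\[
  g(J,Y)~=~|Y|-\sum_{t\in J}\nu_t(Y).
\]
Call the pair $(J,Y)$ \emph{active} if $\nu_t(Y)>0$ for every $t\in J$. Any pair can be made active,
without changing $g$, by deleting indices from $J$.

\begin{theorem}\label{thm:glue}
Let $D$ and $\tau$ be positive integers. Suppose that every active pair satisfies
\begin{equation}\label{eq:large}
  g(J,Y)\ge0 \ \text{ if } |J|<\tau,
  \qquad\text{and}\qquad
  g(J,Y)\ge D \ \text{ if } \tau\le|J|\le2\tau-2 .
\end{equation}
Then
\begin{equation}\label{eq:rho}
  \rho(X)~=~\min\Big\{\,D,\ \min\{\,g(J,Y)\;:\;Y\supseteq X,\ |J|<\tau\,\}\Big\}
\end{equation}
is the rank function of a matroid on $\Omega$.
\end{theorem}

If $\nu_t(Y)=(|Y\cap A_t|-b_t)_+$ with $0 \le b_t\le|A_t|$, then $g(J,\bigcup_{t\in J}A_t)$ is the function
used in~\cite{BH}, and \eqref{eq:large} corresponds to their largeness condition. The proof rests on an
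uncrossing inequality that we will use again in Section~\ref{sec:power}.

\begin{lemma}\label{lem:uncross}
Let $(f_t)$ be monotone supermodular set functions. For all index sets $J_1,J_2$ and all sets $Y_1,Y_2$,
\[
  \sum_{t\in J_1}f_t(Y_1)+\sum_{t\in J_2}f_t(Y_2)
  ~\le~
  \sum_{t\in J_1\cup J_2}f_t(Y_1\cup Y_2)+\sum_{t\in J_1\cap J_2}f_t(Y_1\cap Y_2).
\]
\end{lemma}
\begin{proof}
Compare the two sides one index at a time. If $t$ lies in both $J_1$ and $J_2$, use supermodularity.
If it lies in exactly one, use monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
The function $\rho$ is integer-valued and monotone. It is non-negative by \eqref{eq:large}, and
$\rho(X)\le g(\emptyset,X)=|X|$. It remains to check submodularity for two sets $X_1$ and $X_2$.

\emph{Case 1: one of the sets has rank $D$}, say $X_1$. Then $\rho(X_1\cup X_2)\le\rho(X_1)$ and
$\rho(X_1\cap X_2)\le\rho(X_2)$.

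\emph{Case 2: both ranks are less than $D$.} Write $\rho(X_i)=g(J_i,Y_i)$ with $Y_i\supseteq X_i$ and
$|J_i|<\tau$. By Lemma~\ref{lem:uncross},
\[
  \rho(X_1)+\rho(X_2)~\ge~g(J_1\cup J_2,\,Y_1\cup Y_2)+g(J_1\cap J_2,\,Y_1\cap Y_2).
\]
The second term is at least $\rho(X_1\cap X_2)$ by \eqref{eq:rho}. In the first term, delete indices
to obtain an active pair $(J,Y_1\cup Y_2)$ with $|J|\le2\tau-2$. If $|J|<\tau$, the term is at least
$\rho(X_1\cup X_2)$ by \eqref{eq:rho}. Otherwise it is at least $D\ge\rho(X_1\cup X_2)$ by
\eqref{eq:large}.
\end{proof}

\subsubsection{Assembling the Pieces: Proof of Theorem~\ref{thm:pack}}

We apply Theorem~\ref{thm:glue} to the functions \eqref{eq:nu}. Three properties must be verified.
\begin{itemize}
\item \textbf{P1}: Each $\nu_t$ is a nullity function.
\item \textbf{P2}: Condition \eqref{eq:large} holds, so \eqref{eq:rho} defines a matroid.
\item \textbf{P3}: $\rho(X)=|X|-\nu_t(X)$ for every $t$ and every $X\subseteq B\cup\hat P_t$.
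\end{itemize}

\begin{claim}
Property \textbf{P1} holds.
\end{claim}
\begin{proof}
Let $f(Y)$ be the expression inside the parentheses in \eqref{eq:nu}. It is supermodular, and its
increments lie in $\{0,1\}$ because $B$ and $\hat P_t$ are disjoint. Also $f(\emptyset)=-R$. Hence
$\nu_t=f_+$ vanishes at $\emptyset$ and has increments in $\{0,1\}$. For $x\notin Y$, its increment is
$(y+z)_+-y_+$, where $y=f(Y)$ and $z=f(Y+x)-f(Y)\ge0$. This expression is non-decreasing in $y$ and
$z$, and both are non-decreasing in $Y$. So $\nu_t$ is supermodular.
\end{proof}

The other two properties follow from one estimate.

\begin{claim}\label{clm:cost}
If $(J,Y)$ is active and $Q'\subseteq Q$, then
\[
  |Y\cap Q'|-\sum_{t\in J}\nu_t(Y)~\ge~|P(J)\cap Q'|-\tfrac14R|J| .
\]
\end{claim}
\begin{proof}
For $t\in J$ we have $\nu_t(Y)>0$, so \eqref{eq:nu} gives $\nu_t(Y)+|P_t\setminus Y|\le r+1\le R/4$.
Combine this with $|Y\cap Q'|\ge|P(J)\cap Q'|-\sum_{t\in J}|P_t\setminus Y|$.
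\end{proof}

\begin{claim}
Property \textbf{P2} holds.
\end{claim}
\begin{proof}
Let $(J,Y)$ be active with $|J|\le2\tau$. Claim~\ref{clm:cost} with $Q'=Q$, together with expansion,
gives $g(J,Y)\ge R|J|/2$. This is non-negative, and it is at least $D$ when $|J|\ge\tau$.
\end{proof}

\begin{claim}
Property \textbf{P3} holds.
\end{claim}
\begin{proof}
Since $\tau\ge2$, the pair $(\{t\},X)$ is allowed in \eqref{eq:rho}. So $\rho(X)\le|X|-\nu_t(X)$.

For the reverse inequality, note first that $D\ge|X|$. Now take any $Y\supseteq X$ and any $J$ with
$|J|<\tau$. Put
\[
  Y_0=Y\cap(B\cup\hat P_t),\qquad Q'=Q\setminus P_t,\qquad
  J'=\{\,t'\in J\setminus\{t\}\;:\;\nu_{t'}(Y)>0\,\}.
\]
Since $\nu_t(Y)=\nu_t(Y_0)\ge0$,
\[
  g(J,Y)~\ge~\Big[\,|Y_0|-\nu_t(Y_0)\Big]+\Big[\,|Y\cap Q'|-\sum_{t'\in J'}\nu_{t'}(Y)\Big].
\]
The first bracket is at least $|X|-\nu_t(X)$, because $X\subseteq Y_0$ and $\nu_t$ has increments at
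most $1$. The second bracket is non-negative if $J'=\emptyset$. Otherwise, expansion gives
\[
  |P(J')\cap Q'|~=~|P(J'+t)|-R~\ge~\tfrac34R(|J'|+1)-R~\ge~\tfrac12R|J'| ,
\]
and the second bracket is non-negative by Claim~\ref{clm:cost}.
\end{proof}

Finally, let $S\subseteq B$ and $X\subseteq P_t$, and put $y=\psi_t(S)-|P_t\setminus X|$. Then
$\nu_t(S\cup X)=y_+$ and $\nu_t(S\cup X+p_0)=(y+1)_+$. By \textbf{P3}, the set $S\cup X$ spans $p_0$
exactly when these two values differ by $1$, that is, when $y\ge0$. This is \eqref{eq:rule}, and
Theorem~\ref{thm:pack} is proved. \hfill$\square$

\subsection{Lexicographic Powers of the V\'amos Matroid}\label{sec:power}

We now construct the gadgets. Fix $k\ge1$, and put
\[
  V_0=[k],\qquad V_\ell=[8]\times V_{\ell-1},\qquad r_\ell=k4^\ell .
\]
Thus $V_\ell=[8]^\ell\times[k]$. The $8^\ell$ sets $\{\alpha\}\times[k]$, for $\alpha\in[8]^\ell$, are
the \emph{atoms} of $V_\ell$.

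\begin{theorem}\label{thm:power}
There are nullity functions $\phi_\ell$ on $V_\ell$, with $\phi_0(S)=|S|$ and $\phi_\ell(V_\ell)=r_\ell$,
that have the following property for $\ell\ge1$. If $A\subseteq[8]$ and $u\in[8]$ satisfy
$\mu(A+u)=\mu(A)+1$, then for every $S'\subseteq V_{\ell-1}$,
\begin{equation}\label{eq:lex}
  \phi_\ell\big((A\times V_{\ell-1})\cup(\{u\}\times S')\big)~=~r_{\ell-1}\,\mu(A)+\phi_{\ell-1}(S').
\end{equation}
\end{theorem}

\begin{proof}
Write $r'=r_{\ell-1}$. For $S\subseteq V_\ell$ and $u \in [8]$, let $S_u=\{v:(u,v)\in S\}$. Define
\[
  F(K,S)=r'\mu(K)+\sum_{u\in K}\big(\phi_{\ell-1}(S_u)-r'\big),
  \qquad
  \phi_\ell(S)=\max_{K\subseteq[8]}F(K,S).
\]
Each $F(K,\cdot)$ has increments in $\{0,1\}$, so $\phi_\ell$ does too. We have
$\phi_\ell(\emptyset)=\max_K r'(\mu(K)-|K|)=0$ and $\phi_\ell(V_\ell)=4r'$. Lemma~\ref{lem:uncross} and
the supermodularity of $\mu$ give
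\[
  F(K,S)+F(\tilde K,\tilde S)~\le~F(K\cup\tilde K,S\cup\tilde S)+F(K\cap\tilde K,S\cap\tilde S).
\]
Choosing $K$ and $\tilde K$ to be maximizers shows that $\phi_\ell$ is supermodular.

Now let $S$ be the set on the left of \eqref{eq:lex}. Removing from $K$ an element outside $A+u$ lowers
the term $r'\mu(K)$ by at most $r'$ and raises the sum by $r'$. So the maximum is attained at some
$K\subseteq A+u$. If $u\notin K$, then $F(K,S)\le r'\mu(A)$. If $u\in K$, then
\[
  F(K,S)~\le~r'\mu(A+u)+\phi_{\ell-1}(S')-r'~=~r'\mu(A)+\phi_{\ell-1}(S'),
\]
with equality for $K=A+u$.
\end{proof}

\section{Lower Bounds for Secret Sharing}\label{sec:lower}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c_0>0$ such that, for every sufficiently large $N$, some connected matroid on $N+1$
elements has a port $\Gamma$ with the following property. For every $0\le\eps<1/3$, every $\eps$-scheme
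for $\Gamma$ has information ratio at least $c_0(1-3\eps)N^{1/155}$. In particular,
$\sigma(\Gamma)=\Omega(N^{1/155})$.
\end{theorem}

We prove three lemmas about entropy and then combine them. The first turns a gadget into a broadcast,
the second makes the messages nearly independent, and the third shows that the broadcast must be long.

\subsection{Gadgets as Broadcasts}

\begin{lemma}\label{lem:cross}
Let $\Gamma$ be a port given by Theorem~\ref{thm:pack}, and let $\xi$ be an $\eps$-scheme for $\Gamma$.
If $S\subseteq B$ and $x\in B$ satisfy $\psi_t(S+x)=\psi_t(S)+1$, then
\[
  I(\xi_{P_t};\xi_x\mid\xi_S)~\ge~1-3\eps .
\]
\end{lemma}
\begin{proof}
Since $\psi_t(S)+1\le r\le R$, we can choose $X\subseteq P_t$ with $|P_t\setminus X|=\psi_t(S)+1$. By
\eqref{eq:rule}, the set $S\cup X$ is not in $\Gamma$, while $S\cup X+x$ and $S\cup P_t$ are. Therefore
\begin{align*}
  I(\xi_{P_t};\xi_x\mid\xi_S)
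  &~\ge~I(\xi_{P_t},\xi_0;\xi_x\mid\xi_S)-H(\xi_0\mid\xi_{S\cup P_t})\\
  &~\ge~I(\xi_0;\xi_x\mid\xi_{S\cup X})-\eps\\
  &~=~H(\xi_0\mid\xi_{S\cup X})-H(\xi_0\mid\xi_{S\cup X+x})-\eps~\ge~1-3\eps . \qedhere
\end{align*}
\end{proof}

\subsection{Making the Messages Nearly Independent}

\begin{lemma}\label{lem:pin}
Let $Y_1,\dots,Y_m$ be random variables of entropy at most $M$, and let $n\le m$. Let $\pi$ be a uniform
permutation of $[m]$ and let $i$ be uniform in $\{0,\dots,m-n\}$, independent of each other and of the
$Y_j$. Put
\[
  Z_\alpha=Y_{\pi(i+\alpha)}\ \text{ for }\alpha\in[n],
  \qquad
  C=(\pi,i,Y_{\pi(1)},\dots,Y_{\pi(i)}).
\]
Then for all distinct $\alpha,\alpha'\in[n]$ and all $A\subseteq[n]\setminus\{\alpha,\alpha'\}$,
\[
  I(Z_\alpha;Z_{\alpha'}\mid Z_A,C)~\le~\frac{M}{m-n+1}.
\]
\end{lemma}
\begin{proof}
For $0\le j<m$, let $e_j=H(Y_{\pi(j+1)}\mid\pi,Y_{\pi(1)},\dots,Y_{\pi(j)})$, so that $0\le e_j\le M$.
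Fix the value of $i$. Since $\pi$ is uniform,
$H(Z_\alpha\mid Z_A,C)=e_{i+|A|}$ and $H(Z_\alpha\mid Z_{\alpha'},Z_A,C)=e_{i+|A|+1}$.
The mutual information is the average of $e_{i+|A|}-e_{i+|A|+1}$ over the $m-n+1$ values of $i$, and
the sum of these differences telescopes to at most $M$.
\end{proof}

\subsection{The Length of the Broadcast}

\begin{lemma}\label{lem:broadcast}
Let $\theta,\eta\ge0$, and let $(Z_v)_{v\in V_\ell}$, $W$ and $C$ be random variables such that
\begin{enumerate}
\item[(a)] $I(W;Z_v\mid Z_S,C)\ge\theta$ whenever $\phi_\ell(S+v)=\phi_\ell(S)+1$, and
\item[(b)] $I(Z_U;Z_{U'}\mid Z_S,C)\le\eta$ whenever $U$ and $U'$ are distinct atoms and $S$ is a union of
other atoms.
\end{enumerate}
Then
\[
  I(W;Z_{V_\ell}\mid C)~\ge~\theta k\,(45/11)^\ell-64^\ell\eta .
\]
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=0$, the chain rule and (a) give $I(W;Z_{V_0}\mid C)\ge\theta k$.

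Let $\ell\ge1$, and let $\Lambda=\theta k(45/11)^{\ell-1}-64^{\ell-1}\eta$ be the bound for $\ell-1$. For
$u\in[8]$, write $Y_u=Z_{\{u\}\times V_{\ell-1}}$. For $A\subseteq[8]$, define
\[
  f(A)=I(W;Y_A\mid C),\qquad e(A)=f(A)-\Lambda\mu(A),\qquad \delta=e([8]).
\]
The plan is to show that $f$ lies within $\delta$ of $\Lambda\mu$, and then to deduce from the
Zhang--Yeung inequality that $\delta$ is large.

\begin{claim}\label{clm:close}
$0\le e(A)\le\delta$ for every $A\subseteq[8]$.
\end{claim}
\begin{proof}
Since $e(\emptyset)=0$, it suffices to show that $e$ is monotone. Let $u\notin A$. Then
\[
  f(A+u)-f(A)~=~I(W;Y_u\mid Y_A,C)~\ge~0 ,
\]
which settles the case $\mu(A+u)=\mu(A)$. Suppose instead that $\mu(A+u)=\mu(A)+1$. Consider the
variables $(Z_{(u,v)})_{v\in V_{\ell-1}}$, the same $W$, and the conditioning variable $C'=(Y_A,C)$.
They satisfy (a) at level $\ell-1$, by \eqref{eq:lex}. They satisfy (b) because $A\times V_{\ell-1}$ is a
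union of atoms disjoint from $\{u\}\times V_{\ell-1}$. By induction, $f(A+u)-f(A)\ge\Lambda$.
\end{proof}

\begin{claim}\label{clm:slack}
$11\delta\ge\Lambda-28\cdot64^{\ell-1}\eta$.
\end{claim}
\begin{proof}
Let $h_0(A)=H(Y_A\mid C)$ and $h_1(A)=H(Y_A\mid W,C)$, so that $h_1=h_0-\Lambda\mu-e$.
Theorem~\ref{thm:zy} gives $\Delta(h_1)\ge0$. Since $\Delta(\mu)=1$, this means that
\[
  \Lambda~\le~\Delta(h_0)-\Delta(e).
\]
The negative coefficients in \eqref{eq:delta} sum to $-11$, so $-\Delta(e)\le11\delta$ by
Claim~\ref{clm:close}.

To bound $\Delta(h_0)$, let $S_1,S_2,S_3$ be disjoint unions of atoms, where $S_1$ and $S_2$ contain
$n_1$ and $n_2$ atoms. The chain rule and (b) give $I(Z_{S_1};Z_{S_2}\mid Z_{S_3},C)\le n_1n_2\eta$. Each
of $Y_a,Y_b,Y_c,Y_d$ covers $2\cdot8^{\ell-1}$ atoms. Bounding the four positive terms of
\eqref{eq:zy} in this way and dropping the negative one, we get
\[
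  \Delta(h_0)~\le~(1+2+3+1)\cdot(2\cdot8^{\ell-1})^2\,\eta~=~28\cdot64^{\ell-1}\eta . \qedhere
\]
\end{proof}

As $\mu([8])=4$, Claim~\ref{clm:slack} yields
\[
  I(W;Z_{V_\ell}\mid C)~=~4\Lambda+\delta
  ~\ge~\frac{45}{11}\Lambda-\frac{28}{11}\,64^{\ell-1}\eta
  ~=~\theta k\Big(\frac{45}{11}\Big)^{\ell}-\frac{73}{11}\,64^{\ell-1}\eta .
\]
This completes the induction, since $73/11\le64$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For integers $\ell,k\ge1$, set
\begin{equation}\label{eq:setup}
  n=8^\ell,\qquad m=2\cdot16^\ell,\qquad r=k4^\ell,\qquad B=[m]\times[k].
\end{equation}
Identify $[8]^\ell$ with $[n]$, so that $V_\ell=[n]\times[k]$. Let $\cT$ be the set of injective maps
$t:[n]\to[m]$. Each $t$ embeds $V_\ell$ in $B$ by $(\alpha,j)\mapsto(t(\alpha),j)$, and we write $t$ for
this embedding as well. Define
\[
  \psi_t(S)~=~\phi_\ell\big(t^{-1}(S)\big)\qquad\text{for }S\subseteq B .
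\]
By Theorem~\ref{thm:power}, $\psi_t$ is a nullity function on $B$ with $\psi_t(B)=r$.

\begin{proposition}\label{prop:bound}
Let $\Gamma$ be a port obtained from Theorem~\ref{thm:pack} for these functions $\psi_t$, with any $R$
and any family $(P_t)$ that satisfy its hypotheses. For $0\le\eps<1/3$, every $\eps$-scheme for $\Gamma$
has information ratio at least
\[
  (1-3\eps)\,\frac{r}{R+r}\,\gamma^\ell .
\]
\end{proposition}

\begin{proof}
Let $\xi$ be an $\eps$-scheme with information ratio $s$. Apply Lemma~\ref{lem:pin} to the variables
$Y_j=\xi_{\{j\}\times[k]}$ for $j\in[m]$, each of which has entropy at most $ks$. The random permutation
$\pi$ and offset $i$ are chosen independently of the whole scheme. They determine a random $t\in\cT$ by
$t(\alpha)=\pi(i+\alpha)$, and a set $B_0=\{\pi(1),\dots,\pi(i)\}\times[k]$ that is disjoint from
$t(V_\ell)$. Put
\[
  Z_v=\xi_{t(v)}\ \text{ for }v\in V_\ell,\qquad W=\xi_{P_t},\qquad C=(\pi,i,\xi_{B_0}).
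\]

We check the hypotheses of Lemma~\ref{lem:broadcast}. Since $m-n+1\ge16^\ell$, Lemma~\ref{lem:pin}
gives (b) with $\eta=ks/16^\ell$. For (a), suppose that $\phi_\ell(S+v)=\phi_\ell(S)+1$, and fix the
values of $\pi$ and $i$. Adding $t(v)$ to $t(S)\cup B_0$ increases $\psi_t$, so Lemma~\ref{lem:cross}
gives
\[
  I\big(\xi_{P_t};\xi_{t(v)}\mid\xi_{t(S)\cup B_0}\big)~\ge~1-3\eps .
\]
Averaging over $\pi$ and $i$ proves (a) with $\theta=1-3\eps$.

Now $H(W\mid C)\le Rs$, because $C$ determines $t$ and $|P_t|=R$. By Lemma~\ref{lem:broadcast},
\[
  Rs~\ge~I(W;Z_{V_\ell}\mid C)~\ge~(1-3\eps)\,k(45/11)^\ell-k4^\ell s~=~(1-3\eps)\,r\gamma^\ell-rs .
\]
Rearranging proves the proposition.
\end{proof}

It remains to choose the parameters and the expander. The following standard lemma is proved in
Appendix~\ref{app:expander}.

\begin{lemma}\label{lem:expander}
If $R\ge\log_2|\cT|+2$ and $L\ge1$ are integers, then a set of size $256LR$ has an $(R,L)$-expanding
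family of subsets indexed by $\cT$.
\end{lemma}

Take
\[
  k=\ell2^\ell,\qquad r=\ell8^\ell,\qquad R=6r .
\]
Since $r\ge8$, we have $R\ge4(r+1)$. Also $\log_2|\cT|\le n\log_2m=8^\ell(4\ell+1)\le5r\le R-2$. So
Lemma~\ref{lem:expander} supplies an $(R,2\tau)$-expanding family in a set $Q$ with
$|Q|=512\tau R\le512(2D+R)\le1536D$. Here $|B|=2\ell32^\ell\ge R+1$, and hence $D\le2|B|$.

Theorem~\ref{thm:pack} and Proposition~\ref{prop:bound} now give a port with at most
\[
  N_\ell~:=~3073|B|~=~6146\,\ell\,32^\ell
\]
participants, for which every $\eps$-scheme has ratio at least $(1-3\eps)\gamma^\ell/7$.

The inequality $\ln(1+x)\ge2x/(2+x)$ gives $\ln\gamma\ge2/89$. Thus $155\ln\gamma>3.48>\ln32$, and so
$N_\ell=O(\gamma^{155\ell})$. Given a large $N$, let $\ell$ be the largest integer with $N_\ell\le N$.
Then $N<N_{\ell+1}=O(\gamma^{155\ell})$, which means that $\gamma^\ell=\Omega(N^{1/155})$.

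Finally, delete the elements outside the connected component of $p_0$. They do not affect whether a
set is authorized, so a scheme for the smaller port extends to the original one with constant shares.
Then add parallel copies of a participant until there are exactly $N$. This keeps the matroid
connected, and a scheme for the enlarged port restricts to a scheme for the smaller one. The lower bound
is therefore preserved, and Theorem~\ref{thm:main} follows. \hfill$\square$

\subsection{Extensions}

The only random choice in the construction is the expander. At the cost of halving the exponent, it can
be replaced by the familiar set system of graphs of low-degree polynomials.

\begin{theorem}\label{thm:explicit}
For every $\ell\ge1$ there is a matroid, defined by an explicit formula, that has a port $\Gamma$ on
$N=\Theta(1024^\ell)$ participants with $\sigma(\Gamma)\ge\gamma^\ell/9=\Omega(N^{1/309})$.
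\end{theorem}
\begin{proof}
In \eqref{eq:setup} take $k=8^\ell$, so that $r=32^\ell$ and $|B|=2\cdot128^\ell$. Let $R=q=8r$, which is
a power of two with $q\ge m$ and $q\ge4(r+1)$. Regard $[m]$ as a subset of $\bF_q$, and let $Q=\bF_q^2$.
For $t\in\cT$, let $P_t$ be the graph of the polynomial $\sum_{\alpha=1}^n t(\alpha)x^{\alpha-1}$.

Two distinct graphs share fewer than $n$ points. Hence
$|P(J)|\ge q|J|-n|J|^2/2\ge\frac34q|J|$ whenever $|J|\le q/(2n)=4\cdot4^\ell$. Moreover,
\[
  2\tau~\le~4|B|/R+8~=~4^\ell+8~\le~4\cdot4^\ell ,
\]
so the family is $(R,2\tau)$-expanding. Proposition~\ref{prop:bound} gives
$\sigma(\Gamma)\ge\gamma^\ell/9$ for the matroid defined by \eqref{eq:nu} and \eqref{eq:rho}. It has
$N=|B|+q^2=\Theta(1024^\ell)$ participants, and $309\ln\gamma>6.94>\ln1024$.
\end{proof}

We do not claim that the rank function of this matroid can be evaluated in polynomial time.

Next we show that the lower bound is not confined to a few unlucky participants.

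\begin{theorem}\label{thm:total}
For infinitely many $N$ there is a matroid port on $N$ participants for which every perfect scheme
satisfies $\sum_xH(\xi_x)=\Omega(N^{1+1/155})\cdot H(\xi_0)$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be a port from Theorem~\ref{thm:main}, on a set $E$ of $N$ participants. Let
$K\subseteq\bR^E$ be the closure of the set of vectors $(H(\xi_x)/H(\xi_0))_{x\in E}$ of its perfect
schemes. Running independent copies of two schemes side by side shows that $K$ is convex. It is
disjoint from the open convex set $(-\infty,\sigma(\Gamma))^E$. A separating hyperplane therefore gives
weights $\lambda_x\ge0$, summing to $1$, such that $\sum_x\lambda_xy_x\ge\sigma(\Gamma)$ for all $y\in K$.

Replace each $x \in E$ by $\lfloor N\lambda_x\rfloor+1$ parallel elements. The new port has between $N$ and
$2N$ participants. Given a perfect scheme for it, keep the smallest share among the copies of each $x$.
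This is a perfect scheme for $\Gamma$, with some vector $y\in K$. The total entropy of all the shares is
then at least $\sum_xN\lambda_xy_x\ge N\sigma(\Gamma)$.
\end{proof}

\section{Implications for Linear Programming Bounds}\label{sec:lp}

Most lower bounds on the information ratio come from the following linear program. Its variables are the
values of a monotone submodular function $h$ on the subsets of $E+p_0$, with $h(\emptyset)=0$ and
$h(\{p_0\})=1$. The difference $h(A+p_0)-h(A)$ must equal $0$ for $A\in\Gamma$ and $1$ for
$A\notin\Gamma$. The minimum of $\max_{x\in E}h(\{x\})$ is the \emph{Shannon bound} $\kappa(\Gamma)$. Let
$\kappa_{\mathrm{ZY}}(\Gamma)$ be the value obtained when the Zhang--Yeung inequality is also imposed on
every quadruple of subsets. Then $\kappa\le\kappa_{\mathrm{ZY}}\le\sigma$.

\begin{corollary}
The ports of Theorem~\ref{thm:main} satisfy $\kappa(\Gamma)=1$ and
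$\kappa_{\mathrm{ZY}}(\Gamma)=\Omega(N^{1/155})$.
\end{corollary}
\begin{proof}
The rank function is a feasible solution, so $\kappa(\Gamma)\le1$, and $\kappa\ge1$ holds for every
nontrivial access structure. Every quantity in the proof of Proposition~\ref{prop:bound} is an average,
over $\pi$ and $i$, of a linear combination of joint entropies of the shares and the secret. The proof
uses only monotonicity, submodularity and conditional instances of \eqref{eq:zy}. The coefficients in
\eqref{eq:delta} sum to zero, so a conditional instance is the ordinary instance in which the
conditioning set is added to each of the four sets. The proof therefore applies to every feasible $h$.
\end{proof}

Beimel and Orlov~\cite{BO} showed that $\kappa_{\mathrm{ZY}}=O(N)$ for every access structure. So the
largest possible ratio $\kappa_{\mathrm{ZY}}/\kappa$ on $N$ participants is $N^{\Theta(1)}$.

\section{Conclusions}

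We have shown that matroid ports can require shares that are polynomially larger than the secret, even
though the Shannon bound for every port is $1$. The proof amplifies the small defect of the V\'amos
matroid by lexicographic products. It then places a copy of the amplified matroid on every tuple of a
pool of participants, so that a scheme cannot escape by correlating the shares. Expansion and
truncation keep the resulting matroid small.

Two questions remain. First, our exponent is surely not optimal. It is limited by the constant $45/44$,
and a base matroid with a larger defect relative to its size would improve it. Second, the rank of our
matroids is linear in the number of participants. We do not know whether ports of matroids of rank $3$,
or of any other fixed rank, can require polynomially large shares.

\appendix

\section{Existence of Expanding Families}\label{app:expander}

The following is the usual probabilistic argument for lossless expanders. A variant appears
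in~\cite{BH}.

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
Let $Q=[R]\times[256L]$. For each $t$ independently, let $P_t$ be the graph of a uniformly random
function from $[R]$ to $[256L]$. Then $|P_t|=R$.

Fix $J\subseteq\cT$ with $|J|=j$, where $1\le j\le L$, and reveal the $Rj$ points of these graphs one at
a time. Whatever has been revealed so far, the next point coincides with an earlier one with probability
at most $j/(256L)\le1/256$. If $|P(J)|<\frac34Rj$, then more than $Rj/4$ of the steps produce a
coincidence. There are at most $2^{Rj}$ choices for the set of such steps, so this has probability at
most $2^{Rj}\cdot256^{-Rj/4}=2^{-Rj}$. Summing over all $J$, the probability that the family is not
expanding is at most
\[
  \sum_{j\ge1}\big(|\cT|\,2^{-R}\big)^j~\le~\sum_{j\ge1}4^{-j}~<~1 . \qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BH}
M.-F. Balcan and N. J. A. Harvey.
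Submodular functions: Learnability, structure, and optimization.
arXiv:1008.2159. Preliminary version in \emph{STOC}, 2011.

\bibitem{BBFP}
M. Bamiloshin, A. Ben-Efraim, O. Farr\`as and C. Padr\'o.
Common information, matroid representability, and secret sharing schemes.
\emph{Designs, Codes and Cryptography} 89, 2021. arXiv:2002.08108.

\bibitem{Beimel}
A. Beimel. Secret-sharing schemes: A survey. In \emph{IWCC}, 2011.

\bibitem{BL}
A. Beimel and N. Livne. On matroids and nonideal secret sharing.
\emph{IEEE Transactions on Information Theory} 54, 2008.

\bibitem{BLP}
A. Beimel, N. Livne and C. Padr\'o. Matroids can be far from ideal secret sharing. In \emph{TCC}, 2008.

\bibitem{BO}
A. Beimel and I. Orlov. Secret sharing and non-Shannon information inequalities.
\emph{IEEE Transactions on Information Theory} 57, 2011.

\bibitem{BKL}
A. Blasiak, R. Kleinberg and E. Lubetzky.
Lexicographic products and the power of non-linear network coding. In \emph{FOCS}, 2011. arXiv:1108.2489.

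\bibitem{BD}
E. F. Brickell and D. M. Davenport. On the classification of ideal secret sharing schemes.
\emph{Journal of Cryptology} 4, 1991.

\bibitem{Csirmaz}
L. Csirmaz. The size of a share must be large. \emph{Journal of Cryptology} 10, 1997.

\bibitem{Farras}
O. Farr\`as. Secret sharing schemes for ports of matroids of rank 3. \emph{Kybernetika} 56, 2020.

\bibitem{FKMP}
O. Farr\`as, T. Kaced, S. Mart\'in and C. Padr\'o.
Improving the linear programming technique in the search for lower bounds in secret sharing.
\emph{IEEE Transactions on Information Theory} 66, 2020.

\bibitem{GR}
E. G\"urp{\i}nar and A. Romashchenko.
How to use undiscovered information inequalities: Direct applications of the copy lemma.
In \emph{ISIT}, 2019.

\bibitem{MP}
J. Mart\'i-Farr\'e and C. Padr\'o. On secret sharing schemes, matroids and polymatroids.
In \emph{TCC}, 2007.

\bibitem{MB}
J. R. Metcalf-Burton.
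Improved upper bounds for the information rates of the secret sharing schemes induced by the V\'amos
matroid. \emph{Discrete Mathematics} 311, 2011.

\bibitem{Montanari}
A. Montanari. Estimating random variables from random sparse observations.
\emph{European Transactions on Telecommunications} 19, 2008.

\bibitem{Oxley}
J. Oxley. \emph{Matroid Theory}. Oxford University Press, second edition, 2011.

\bibitem{RT}
P. Raghavendra and N. Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem{Seymour}
P. D. Seymour. On secret-sharing matroids. \emph{Journal of Combinatorial Theory, Series B} 56, 1992.

\bibitem{Williamson}
C. Williamson. Secret sharing at the Shannon ceiling. arXiv:2608.17047, 2026.

\bibitem{ZY}
Z. Zhang and R. W. Yeung. On characterization of entropy function via information inequalities.
\emph{IEEE Transactions on Information Theory} 44, 1998.

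\end{thebibliography}

\end{document}
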